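\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimuB}{\overline{\dim}_{\mathrm B}}
\newcommand{\dimAs}[1]{\dim_{\mathrm A}^{#1}}
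\newcommand{\dimuAs}[1]{\overline{\dim}{}_{\mathrm A}^{#1}}
\newcommand{\hks}{h_{\mathrm{KS}}}
\newcommand{\hmap}{h_{\mathrm{map}}}
\newcommand{\rmax}{\rho_{\max}}

\title[Branching functions without separation]
{Branching functions of inhomogeneous self-similar sets without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Orgov\'anyi and Rutar computed the two-scale branching function of an
inhomogeneous attractor whose cylinders do not concentrate. We prove their
formula, with no separation condition, for self-similar systems on the line
whose contraction ratios are algebraic or logarithmically commensurable. The
translations are arbitrary and exact overlaps are allowed.

For the part of the formula which governs box dimensions, we need no
assumption on the ratios either. This proves a conjecture of Baker, Fraser and
M\'ath\'e. The main tools are an entropy-rate formula for arbitrary ergodic
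measures, and a formula for the dimension of any self-similar subset of the
line in terms of the growth of its semigroup.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Many dimensions of a non-empty bounded set $E\subset\R^d$ can be read from its
covering numbers. Let $N_r(E)$ be the least number of balls of radius $r$ which
cover $E$. With logarithms in base $2$, put
\[
 g_E(u)=\log N_{2^{-u}}(E),\qquad
 \beta_E(u,v)=\log\sup_{x\in E}N_{2^{-u}}\bigl(E\cap B(x,2^{-v})\bigr)
 \qquad(0\le v\le u).
\]
The lower and upper limits of $g_E(u)/u$ are the box dimensions of $E$. The
function $\beta_E$ is the \emph{two-scale branching function} of Orgov\'anyi
and Rutar \cite{OR}. It satisfies $\beta_E(u,0)=g_E(u)+O(1)$, and it also
determines the Assouad spectrum and upper Assouad spectrum: for $0\le\theta<1$,
\[
 \dimAs\theta E=\limsup_{u\to\infty}\frac{\beta_E(u,\theta u)}{u-\theta u},
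 \qquad
 \dimuAs\theta E=\limsup_{u\to\infty}\sup_{0\le v\le\theta u}
 \frac{\beta_E(u,v)}{u-v}.
\]

In this paper, an \emph{IFS} is a finite non-empty family of maps
$f_i(x)=\lambda_ix+t_i$ of $\R$, indexed by $i\in\I$, with
$0<|\lambda_i|<1$. We denote its attractor by $K$ and write $h=\dimH K$. Given
a non-empty compact set $F\subset\R$, the \emph{inhomogeneous attractor} is the
unique compact set $\Lambda$ with
\[
 \Lambda=F\cup\bigcup_{i\in\I}f_i(\Lambda).
\]
Following \cite{OR}, define
\[
 \Phi_h(\beta)(u,v)=\max\Bigl\{\sup_{0\le z\le v}\beta(u-z,v-z),\
 \sup_{v\le z\le u}\bigl(h(z-v)+\beta(u-z,0)\bigr)\Bigr\}.
\]
It is shown in \cite[Theorem~D]{OR}, for a class of systems on metric spaces
which includes ours, that
\begin{equation}\label{e:main}
 \beta_\Lambda(u,v)=\Phi_h(\beta_F)(u,v)+o(u)
 \qquad\text{uniformly in }0\le v\le u,
\end{equation}
provided that the IFS is \emph{asymptotically bounded}. This means that an
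$r$-ball meets only $r^{-o(1)}$ cylinders of size $r$, counted with
multiplicity. The hypothesis follows from the open set condition, and from
exponential separation when $h<1$ \cite{Shm}. It fails whenever there is an
\emph{exact overlap}, that is, whenever two different compositions of the
$f_i$ coincide.

Our aim is to remove this hypothesis on the line. We do so in two ways.
\begin{itemize}
\item We prove \eqref{e:main} for all translations, under an assumption on the
contraction ratios alone.
\item We prove the case $v=0$ of \eqref{e:main} for every IFS.
\end{itemize}
We now state these results, followed by the results on homogeneous attractors
from which they are derived.

\subsection{The two-scale formula}
We will work with the following class of systems.

\begin{definition}\label{d:adm}
An IFS is \emph{admissible} if at least one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
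\item All the ratios $\lambda_i$ are algebraic.
\item All the quotients $\log|\lambda_i|/\log|\lambda_j|$ are rational.
\item There is a $C>0$ such that, for infinitely many $n$, any two
compositions of length $n$ with the same ratio either are equal or have
translation parts at least $2^{-Cn}$ apart.
\end{enumerate}
\end{definition}

Conditions (a) and (b) say nothing about the translations, and (b) includes
every IFS with a common contraction ratio. Condition (c) is the weakening of
exponential separation which permits exact overlaps.

\begin{itheorem}\label{t:A}
For every admissible IFS and every non-empty compact $F\subset\R$, formula
\eqref{e:main} holds with $h=\dimH K$. In particular, for $0\le\theta<1$,
\[
 \dimAs\theta\Lambda=\max\{\dimH K,\ \dimuAs\theta F\}.
\]
\end{itheorem}

When $F$ is a point of $K$, this reads $\beta_K(u,v)=h(u-v)+o(u)$. Thus the
Assouad spectrum and the quasi-Assouad dimension of $K$ are equal to
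$\dimH K$. This equality has been conjectured for all self-similar sets; see
\cite[\S7.3]{FraBook} and \cite{FraFlat}. On the line it was known under the
weak separation property \cite{FHOR} and under exponential separation
\cite{FY,Shm}. It is false for the Assouad dimension itself \cite{FHOR}.

\subsection{Box dimensions}
At a single scale, admissibility is unnecessary.

\begin{itheorem}\label{t:B}
For every IFS on $\R$ and every non-empty compact $F\subset\R$,
\[
 g_\Lambda(u)=\sup_{0\le z\le u}\bigl(hz+g_F(u-z)\bigr)+o(u).
\]
In particular, $\dimuB\Lambda=\max\{\dimH K,\ \dimuB F\}$.
\end{itheorem}

Since $\dimH K=\dimuB K$, the last statement is the conjecture of Baker,
Fraser and M\'ath\'e \cite[Conjecture~5.3]{BFM}, which is also highlighted in
the survey \cite{FraSurvey}. They proved it under the weak separation property
and showed that it fails in higher dimensions. If there are no exact overlaps,
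it follows from Fraser's upper bound \cite{Fra12} and the recent solution of
the exact overlaps conjecture \cite{KK,OAI}. Theorem~\ref{t:B} allows
arbitrary overlaps, and it determines the lower box dimension as well.

\subsection{Ergodic measures and counting maps}
Covering numbers see all cylinders, including those which are atypical for
every self-similar measure. For this reason we need to understand general
ergodic measures.

For a word $a=i_1\cdots i_n$, write
$f_a=f_{i_1}\circ\cdots\circ f_{i_n}$, $f_a(x)=\lambda_ax+t_a$, and
$\rho(a)=-\log|\lambda_a|$. The empty word gives the identity. Let $\mu$ be a
shift-invariant probability measure on $\I^\N$, and let $\omega$ have law
$\mu$. We write $\pi\mu$ for the law of
$\lim_n f_{\omega_1\cdots\omega_n}(0)$ and set
\[
 \chi(\mu)=\E\rho(\omega_1),\qquad
 \hmap(\mu)=\lim_{n\to\infty}\frac1nH(f_{\omega_1\cdots\omega_n}).
\]
Here $H$ is Shannon entropy, and the limit exists by subadditivity. If $\mu$
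is ergodic, then $\pi\mu$ is exact dimensional by a theorem of Feng and Hu
\cite[Theorem~2.8]{FH}: the quotient $\log\pi\mu(B(x,r))/\log r$ converges
almost everywhere, as $r\to0$, to a constant $\dim\pi\mu$. This is the only
result on iterated function systems which our proofs take from the literature.

\begin{itheorem}\label{t:C}
If the IFS is admissible and $\mu$ is ergodic, then
\[
 \dim\pi\mu=\min\{1,\hmap(\mu)/\chi(\mu)\}.
\]
\end{itheorem}

For Bernoulli measures, this formula was recently proved for every IFS by
OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}, after work of Hochman
\cite{Hoc}, Varj\'u \cite{VarT}, Rapaport \cite{Rap} and others. For ergodic
measures it was proved under exponential separation by Jordan and Rapaport
\cite{JR}, using \cite{Shm}.

As in \cite{KK,OAI}, we study entropy at very fine scales by adding
independent copies of a finite block. Those papers then accumulate
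contributions from independent blocks of the coding, which a general ergodic
measure does not provide. We show instead that the entropy of one block of
length $n$ is essentially carried by $O(n)$ deterministic scales, and we
exclude this by an estimate of mutual information which is uniform in the
scale.

Next, let $\rmax$ and $\rho_{\min}$ be the largest and smallest of the numbers
$\rho(i)$. For $z\ge0$, define
\[
 S(z)=\{f_a:z\le\rho(a)<z+\rmax\},\qquad
 M(z)=\sup_{x\in\R}\#\{f\in S(z):|f(0)-x|\le2^{-z}\}.
\]
We stress that $S(z)$ is a set of maps, so that words which overlap exactly are
counted once. The \emph{growth exponent} of the IFS is
$s=\limsup_{z\to\infty}z^{-1}\log\#S(z)$.

\begin{itheorem}\label{t:D}
Consider an IFS with growth exponent $s$.
\begin{enumerate}
\item We have $\dimH K=\min\{1,s\}$.
\item If the IFS is admissible, then
$\limsup_{z\to\infty}z^{-1}\log M(z)=\max\{0,s-1\}$.
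\end{enumerate}
\end{itheorem}

In particular, an admissible IFS with $h<1$ satisfies the asymptotically weak
separation condition of Feng \cite{Feng}. Part (i) holds for arbitrary ratios
because we can pass to a free subsystem with a common ratio while losing
arbitrarily little growth.

Part (ii) also has a consequence for the Bernoulli convolution $\nu_\lambda$,
the law of $\sum_{n\ge0}\pm\lambda^n$ with independent fair signs.

\begin{corollary}\label{c:BC}
If $\lambda\in(1/2,1)$ is transcendental, then
$\sup_x\nu_\lambda(B(x,r))\le r^{1-o(1)}$ as $r\to0$. Hence $\nu_\lambda$ has
$L^q$ dimension $1$ for every $q>1$.
\end{corollary}

Varj\'u \cite{VarT} proved that these measures have Hausdorff dimension $1$,
and Shmerkin \cite{Shm} proved the same bound as above under exponential
separation.

\subsection{Further thoughts: the remaining hypotheses}
The restriction to similarities of the line is needed. In \S\ref{ss:ex} we
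give a planar self-similar set, with equal ratios and algebraic parameters,
whose Assouad spectrum exceeds its box dimension. We also give two M\"obius
maps of an interval for which Theorem~\ref{t:B} fails.

We have not been able to remove admissibility from Theorem~\ref{t:A}, and we
know of no counterexample. It enters only in \S\ref{ss:C}, through the sumset
bound \eqref{e:sumset} or through condition (c). For unrelated transcendental
ratios, different words involve different monomials in the $\lambda_i$, and
the counting behind \eqref{e:sumset} breaks down.

\section{Dimensions of ergodic measures}\label{s:erg}

In this section we prove Theorem~\ref{t:C}. Until \S\ref{ss:C}, the IFS is
arbitrary.

Fix an ergodic measure $\mu$ and extend $\omega$ to a stationary sequence
$(\omega_k)_{k\in\Z}$. Write $\omega_k^l=\omega_k\cdots\omega_l$ and
\[
 G_n=f_{\omega_1^n},\qquad G_n(x)=R_nx+B_n,\qquad
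 X_n=\lim_{l\to\infty}f_{\omega_{n+1}^l}(0),\qquad X=X_0.
\]
Then $X=B_n+R_nX_n$, and each $X_n$ has law $\pi\mu$. Put
$\alpha=\dim\pi\mu$, $\chi=\chi(\mu)$ and $m=m(n)=\lfloor\chi n\rfloor$.

A \emph{$j$-cell} is a half-open dyadic interval of length $2^{-j}$. We write
$[x]_j$ for the $j$-cell containing $x$, and $H_j=H([X]_j)$. Exact
dimensionality gives $H_j=\alpha j+o(j)$. Mutual information is denoted by
$I(\cdot\,;\cdot)$ and Kolmogorov--Sinai entropy by $\hks$.

\subsection{Information estimates}
We begin with three elementary observations. The ratio $R_n$ depends only on
how often each letter occurs in $\omega_1^n$. Together with the ergodic
theorem, this gives
\begin{equation}\label{e:ratio}
 H(R_n)=O(\log(n+1)),\qquad \E|\rho(\omega_1^n)-m|=o(n).
\end{equation}
Next, by stationarity,
\begin{equation}\label{e:indep}
 I\bigl(\omega_1^n;(\omega_k)_{k>n}\bigr)
 =I\bigl(\omega_1^n;(\omega_k)_{k\le0}\bigr)
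 =H(\omega_1^n)-n\hks(\mu)=o(n).
\end{equation}
Finally, let $Z_n=(R_n,\lfloor B_n/R_n\rfloor)$. Since $|X-B_n|=O(|R_n|)$,
knowing $R_n$ and one of $[X]_m$, $[B_n]_m$, $Z_n$ leaves
$O(2^{|\rho(\omega_1^n)-m|})$ possibilities for each of the others. By
\eqref{e:ratio},
\begin{equation}\label{e:equiv}
 H(U\mid U')=o(n)\quad\text{and}\quad H(U)=\alpha\chi n+o(n)
 \qquad\text{for }U,U'\in\{[X]_m,[B_n]_m,Z_n\}.
\end{equation}

The first assertion below is a form of the projection entropy formula of
\cite{FH}. The point of the second is that it holds at every depth.

\begin{lemma}\label{l:info}
We have $I(G_n;X)=\alpha\chi n+o(n)$. Moreover, as $T\to\infty$,
\[
 \sup_{j\ge0}(H_{j+T}-H_j)\le\alpha T+o(T).
\]
\end{lemma}
\begin{proof}
The preimages under $G_n$ of the $(j+m)$-cells are intervals of length
$2^{-j-m+\rho(\omega_1^n)}$. By \eqref{e:ratio} and then \eqref{e:indep},
\[
 H([X]_{j+m}\mid G_n)=H([X_n]_j\mid G_n)+o(n)=H_j+o(n),
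\]
uniformly in $j\ge0$. Therefore, again uniformly,
\begin{equation}\label{e:incr}
 H_{j+m}-H_j=I(G_n;[X]_{j+m})+o(n).
\end{equation}
For fixed $n$, the Ces\`aro means in $j$ of the left side tend to $\alpha m$,
while $I(G_n;[X]_{j+m})$ increases to $I(G_n;X)$. This proves the first
assertion, and shows that \eqref{e:incr} is at most $\alpha m+o(n)$ for all
$j$. For the second assertion, take the least $n$ with $m(n)\ge T$.
\end{proof}

\subsection{Non-saturation at every scale}
We now upgrade this entropy bound to a covering bound. The conclusion
resembles the uniform entropy dimension of \cite{Hoc}, but involves no
averaging over scales.

\begin{lemma}\label{l:nonsat}
Let $\alpha'>\alpha$ and $\eps>0$. For all sufficiently large $T$ and every
$j\ge T$, there is a union $E$ of $j$-cells such that
$\PP(X\in E)\ge1-\eps$ and each $(j-T)$-cell contains at most $2^{\alpha'T}$
of these cells.
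\end{lemma}
\begin{proof}
Put $i=j-T$. On the $j$-cells of positive measure, define
\[
 J(x)=\frac1T\log\frac{\pi\mu([x]_i)}{\pi\mu([x]_j)}\ge0.
\]
For any $c$, the set $\{J\le c\}$ has at most $2^{cT}$ of its $j$-cells in
each $i$-cell. We claim that, for each $\delta>0$,
\begin{equation}\label{e:lowtail}
 \PP\bigl(J(X)\le\alpha-2\delta\bigr)\to0
 \qquad\text{as $T\to\infty$, uniformly in $i\ge0$.}
\end{equation}
Given the claim, $\E(\alpha-J(X))^+\to0$ uniformly. Since
$\E J(X)\le\alpha+o(1)$ by Lemma~\ref{l:info}, also
$\E(J(X)-\alpha)^+\to0$ uniformly. By Markov's inequality, we can then take
$E=\{J\le\alpha'\}$.

To prove \eqref{e:lowtail}, let $A=\{J\le\alpha-2\delta\}$. Let $\mathcal N$
be the random set of $k\ge0$ with $i\le\rho(\omega_{1-k}^0)<i+\rmax$. It has
at most $C_0=1+\rmax/\rho_{\min}$ elements. Let $\mathcal A$ be the family of
$T$-cells which meet
\[
 K\cap\bigcup_{k\in\mathcal N}f_{\omega_{1-k}^0}^{-1}(A).
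\]
This family is a function of $(\omega_k)_{k\le0}$. For $k\in\mathcal N$, the
set $f_{\omega_{1-k}^0}(K)$ meets $O(1)$ of the $i$-cells, so
$\#\mathcal A=O(2^{(\alpha-2\delta)T})$. By stationarity,
\begin{align*}
 \PP(X\in A)
 &\le\sum_{k\ge0}\PP\bigl(i\le\rho(\omega_1^k)<i+\rmax,\ G_k(X_k)\in A\bigr)\\
 &=\sum_{k\ge0}\PP\bigl(k\in\mathcal N,\ f_{\omega_{1-k}^0}(X)\in A\bigr)
 \le C_0\,\PP([X]_T\in\mathcal A).
\end{align*}
Taking the least $n$ with $m(n)\ge T$, we see from \eqref{e:indep} and
\eqref{e:equiv} that
\[
 I([X]_T;\mathcal A)\le I\bigl(\omega_1^n;(\omega_k)_{k\le0}\bigr)
 +H([X]_m\mid\omega_1^n)=o(T).
\]

Consider the event that $[X]_T\in\mathcal A$ and
$\pi\mu([X]_T)\le2^{-(\alpha-\delta)T}$. Let $p$ be its probability, and let
$q$ be its probability when $[X]_T$ and $\mathcal A$ are sampled
independently. Then $q=O(2^{-\delta T})$. The data processing inequality for
relative entropy gives $p\log(1/q)\le I([X]_T;\mathcal A)+1$, so $p\to0$. On
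the other hand, $\PP(\pi\mu([X]_T)>2^{-(\alpha-\delta)T})\to0$ by exact
dimensionality. None of these bounds depends on $i$, and \eqref{e:lowtail}
follows.
\end{proof}

\subsection{Pairs at fine scales}
For a finitely supported real random variable $Y$ and $j\in\Z$, let
\[
 p_j(Y)=\max\PP\bigl(2^{-j}\le|Y'-Y''|<2^{1-j}\bigr),
\]
where the maximum is over all couplings $(Y',Y'')$ of the law of $Y$ with
itself. This is the pair capacity used in \cite{OAI}; see also \cite{VarA}.

The next proposition is the main step. The idea is that both $X$ and $X-B_n$
are almost independent of the fine position of $B_n$. If $B_n$ has many pairs
at some fine scale, then a conditional law of $X$ must be almost invariant
under a translation at that scale. Lemma~\ref{l:nonsat} forbids this.

\begin{proposition}\label{p:few}
Suppose $\alpha<1$. Then for every $p\in(0,1]$,
\[
 \#\{j\ge m:p_j(B_n)\ge p\}=o(n).
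\]
\end{proposition}
\begin{proof}
Write $B=B_n$ and $Y=X-B=R_nX_n$. By \eqref{e:ratio} and \eqref{e:indep},
\[
 I(B;Y)\le I(\omega_1^n;X_n)+H(R_n)=o(n).
\]
By Lemma~\ref{l:info} and \eqref{e:equiv}, for $\tau\in\{0,1/3\}$,
\[
 I(B;X\mid[B+\tau]_m)=I(B;X)-I([B+\tau]_m;X)
 \le I(G_n;X)-I([B]_m;[X]_m)+1=o(n).
\]

Fix $\alpha'\in(\alpha,1)$. Choose $T\ge3$ so that Lemma~\ref{l:nonsat}
applies with $\eps=p/100$ and so that
\begin{equation}\label{e:T}
 2^{T-1}>6\cdot2^{\alpha'T}.
\end{equation}
Put $\eta=2^{-T}p/100$. Given $j$ and $\tau$, define the coarse and fine cells
\[
 C=[B+\tau]_{j-T},\qquad D=[B+\tau]_{j+2T}.
\]
By the chain rule, the sum of $I(D;X\mid C)+I(D;Y\mid C)$ over all
$j\ge m+T$ is at most
\[
 3T\bigl(I(B;X\mid[B+\tau]_m)+I(B;Y)\bigr)=o(n).
\]
Thus all but $o(n)$ of the integers $j\ge m$ satisfy $j\ge m+T$ and
\begin{equation}\label{e:goodscale}
 I(D;X\mid C)+I(D;Y\mid C)\le\eta^2\qquad\text{for both values of }\tau.
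\end{equation}
We show that $p_j(B)<p$ for every such $j$.

Suppose not, and take a coupling which attains $p_j(B)$. The endpoints of the
two coarse grids are at least $2^{T-j}/3>2^{1-j}$ apart. So for one value of
$\tau$, which we now fix, with probability at least $p/2$ the coupled points
have distance in $[2^{-j},2^{1-j})$ and have the same coarse cell.

Let $\nu_C,\nu_D$ be the conditional laws of $X$ given $C$ and $D$, and let
$\zeta_C,\zeta_D$ be those of $Y$. Write
$\|\nu-\nu'\|=\sup_A|\nu(A)-\nu'(A)|$, and take $E$ from
Lemma~\ref{l:nonsat}. By \eqref{e:goodscale} and Pinsker's inequality, and by
the choice of $E$,
\[
 \E\bigl(\|\nu_D-\nu_C\|+\|\zeta_D-\zeta_C\|\bigr)\le2\eta,
 \qquad \E\,\nu_C(\R\setminus E)\le p/100.
\]
Hence, outside an event of probability at most $p/5$, the cells of $B$ satisfy
\begin{equation}\label{e:goodcell}
 \|\nu_D-\nu_C\|+\|\zeta_D-\zeta_C\|\le2^{-T}/5,\qquad \nu_C(E)\ge9/10.
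\end{equation}
As $p/2>2p/5$, there are values $b,b'$ of $B$ with the same coarse cell $C$,
whose fine cells $D,D'$ both satisfy \eqref{e:goodcell}, and such that
$d=b'-b\in[2^{-j},2^{1-j})$.

Let $w=2^{-j-2T}$, and write $A^w$ for the open $w$-neighbourhood of a Borel
set $A$. Since $X=B+Y$,
\[
 \nu_D(A)\le\zeta_D(A^w-b),\qquad
 \zeta_{D'}(A^w-b)\le\nu_{D'}(A^{2w}+d).
\]
Combining these inequalities with \eqref{e:goodcell}, we obtain
\[
 \nu_C(A)\le\nu_C(A^{2w}+d)+2^{1-T}/5.
\]
Iterate this, starting from $A=E$. Since $2^{T+1}w\le2^{-j-2}$, we find that
\[
 \nu_C\bigl(E^{2^{-j-2}}+kd\bigr)\ge1/2\qquad\text{for }0\le k<2^T.
\]
Some point $x$ lies in at least $2^{T-1}$ of these sets. For each such $k$,
choose a point of $E$ within $2^{-j-2}$ of $x-kd$. The chosen points are
$2^{-j-1}$-separated and lie in an interval of length $2^{T+1-j}$. This
interval meets at most three $(j-T)$-cells, and each $j$-cell contains at most
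two of the points. Therefore $2^{T-1}\le6\cdot2^{\alpha'T}$, contrary to
\eqref{e:T}.
\end{proof}

\subsection{From pairs to entropy}
We use the averaged entropy of \cite[\S2.2]{VarA}. For a finitely supported
real random variable $Y$, let
\[
 \bar H_j(Y)=\int_0^1H(\lfloor2^jY+t\rfloor)\,dt,\qquad
 e_j(Y)=\bar H_{j+1}(Y)-\bar H_j(Y).
\]
These quantities are invariant under translation of $Y$. Also
$|\bar H_j(Y)-H([Y]_j)|\le1$, and $\bar H_j(Y)=H(Y)$ for large $j$. If $U$ is
uniform on $[0,2^{-j})$ and independent of $Y$, then
\[
 e_j(Y)=H\bigl([Y+U]_{j+1}\bigm|[Y+U]_j,U\bigr).
\]
Consequently $0\le e_j\le1$, the quantity $e_j$ is concave in the law of $Y$,
and $\sum_je_j(Y)\le H(Y)$.

In the following comparison, it is important that the losses are only
polynomial in $\eps$.

\begin{lemma}\label{l:pairs}
Let $0<\eps\le1$ and $L_\eps=\lceil\log(8/\eps^2)\rceil$.
\begin{enumerate}
\item If $e_j(Y)\ge\eps$, then $p_l(Y)\ge\eps^2/(4L_\eps)$ for some $l$ with
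$j<l\le j+L_\eps$.
\item If $Y_1,\ldots,Y_k$ are independent copies of $Y$, then
\[
 \#\{l\in\Z:p_l(Y)\ge1/k\}\le8H(Y_1+\cdots+Y_k).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $Y'$ be a conditionally independent copy of $Y$ given $U$ and
$[Y+U]_j$. Let $q$ be the conditional probability that $Y+U$ lies in the left
half of its cell. The binary entropy of $q$ is at most $2\sqrt{q(1-q)}$, so
$\E[q(1-q)]\ge\eps^2/4$. Thus $Y+U$ and $Y'+U$ lie in different halves with
probability at least $\eps^2/2$. The probability that $Y+U$ is within
$2^{-j}\eps^2/8$ of the midpoint of its cell is $\eps^2/4$. Hence
\[
 \PP\bigl(2^{-j-L_\eps}\le|Y-Y'|<2^{-j}\bigr)\ge\eps^2/4,
\]
and (i) follows by the pigeonhole principle.

For (ii), suppose $p_l(Y)\ge1/k$. Generate each $Y_i$ by sampling a pair from
an optimal coupling and choosing one of its members by a fair coin. With
probability at least $1-(1-1/k)^k\ge1/2$, some pair has distance
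$d\in[2^{-l},2^{1-l})$. In that case, given all the pairs, the law of the sum
is a mixture of translates of $\frac12(\delta_0+\delta_d)$. This two-point law
has $\bar H_j=\min\{1,2^jd\}$, so it has $e_{l-2}=2^{l-2}d\ge1/4$. By
concavity, $e_{l-2}(Y_1+\cdots+Y_k)\ge1/8$. Now sum over $l$.
\end{proof}

\subsection{Proof of the entropy-rate formula}\label{ss:C}

\begin{proof}[Proof of Theorem~\ref{t:C}]
By \eqref{e:equiv}, $H(G_n)\ge H([B_n]_m)=\alpha\chi n+o(n)$, so
$\alpha\le\min\{1,\hmap(\mu)/\chi\}$. It remains to assume that $\alpha<1$ and
to prove, along some sequence $n\to\infty$, that
\begin{equation}\label{e:goal}
 H(G_n)\le H([B_n]_m)+o(n).
\end{equation}
Let $Q_n(\eps)=\#\{j\ge m:e_j(B_n)\ge\eps\}$. By Lemma~\ref{l:pairs}(i),
\begin{equation}\label{e:Q}
 Q_n(\eps)\le L_\eps\cdot\#\{l>m:p_l(B_n)\ge\eps^2/(4L_\eps)\}.
\end{equation}
Proposition~\ref{p:few} therefore gives $Q_n(\eps)=o(n)$ for each fixed $\eps$.

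First suppose that Definition~\ref{d:adm}(c) holds. We may take $C$ to be an
integer larger than $\chi$. For infinitely many $n$, the map $G_n$ is
determined by $R_n$ and $[B_n]_{Cn}$. For these $n$,
\[
 H(G_n)-H([B_n]_m)\le\sum_{m\le j<Cn}e_j(B_n)+o(n)
 \le Q_n(\eps)+C\eps n+o(n).
\]
As $\eps$ is arbitrary, \eqref{e:goal} follows.

Now suppose that (a) or (b) holds. We claim that there is a constant $C$ such
that, for all $n,k\ge1$, independent copies of $B_n$ satisfy
\begin{equation}\label{e:sumset}
 H\bigl(B_n^{(1)}+\cdots+B_n^{(k)}\bigr)\le Cn\log(2k).
\end{equation}
Indeed, $B_n=\sum_{i\in\I}t_iP_i$, where $P_i$ is the sum of $R_{l-1}$ over
those $1\le l\le n$ with $\omega_l=i$.

In case (a), fix a $\Q$-basis containing $1$ of the number field generated by
the ratios. Multiplication by each $\lambda_i$ is given by a rational matrix;
let $q$ be a common denominator of all the entries. Then $q^nP_i$ has integer
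coordinates of size $2^{O(n)}$. The sum in \eqref{e:sumset} therefore takes at
most $(k2^n)^{O(1)}$ values.

In case (b), all the $|\lambda_i|$ are positive integer powers of one number
$\lambda\in(0,1)$. Then $P_i$ is a polynomial in $\lambda$ of degree $O(n)$
with coefficients in $\{-1,0,1\}$. The sum therefore takes at most
$(2k+1)^{O(n)}$ values. This proves \eqref{e:sumset} in both cases.

Apply Lemma~\ref{l:pairs}(ii) with $k=\lceil4L_\eps/\eps^2\rceil$. By
\eqref{e:Q} and \eqref{e:sumset},
\[
 Q_n(\eps)/n=O\bigl(\log^2(2/\eps)\bigr)
 \qquad\text{uniformly in $n$ and $\eps\in(0,1]$.}
\]
The right side is integrable in $\eps$. By dominated convergence,
\[
 \frac1n\bigl(H(B_n)-\bar H_m(B_n)\bigr)=\frac1n\sum_{j\ge m}e_j(B_n)
 =\int_0^1\frac{Q_n(\eps)}n\,d\eps\longrightarrow0.
\]
Since $H(G_n)\le H(B_n)+H(R_n)$, we obtain \eqref{e:goal}.
\end{proof}

\section{Counting maps}\label{s:count}

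In this section we prove Theorem~\ref{t:D} and Corollary~\ref{c:BC}.

\subsection{Reduced words}
We first convert counts of maps into entropies. Order the finite words by
length, and words of equal length lexicographically. Call a word $a$
\emph{reduced} if it is the first word which represents $f_a$. The order is
compatible with concatenation, so subwords of reduced words are reduced.

Call an invariant measure $\mu$ \emph{reduced} if every $\omega_1^n$ is almost
surely reduced. In that case $G_n$ determines $\omega_1^n$, and so
$\hmap(\mu)=\hks(\mu)$. Almost every ergodic component of a reduced measure is
reduced. By the definition of $s$,
\begin{equation}\label{e:growth}
 \#\{f_a:\rho(a)\le z\}\le2^{sz+o(z)}.
\end{equation}
The Shannon--McMillan--Breiman theorem and the ergodic theorem now give
\begin{equation}\label{e:hs}
 \hks(\mu)\le s\chi(\mu)\qquad\text{for every reduced ergodic measure }\mu.
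\end{equation}

The next lemma follows the usual proof of the variational principle; its
second part is in the spirit of the relative version in \cite{LW}. Recall that
$Z_\ell=(R_\ell,\lfloor B_\ell/R_\ell\rfloor)$ is a function of
$\omega_1^\ell$.

\begin{lemma}\label{l:var}
Let $c>0$.
\begin{enumerate}
\item If $c<s$, there is a reduced ergodic measure $\mu$ with
$\hks(\mu)\ge c\chi(\mu)$.
\item If $c<\limsup_{z\to\infty}z^{-1}\log M(z)$, there is a reduced invariant
measure $\mu$ with
\[
 H_\mu(\omega_1^\ell\mid Z_\ell)\ge c\chi(\mu)\ell-O(\log(\ell+1))
 \qquad\text{for all }\ell\ge1.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Represent the maps in $S(z)$ by reduced words and sort them by their letter
counts. The number of classes is polynomial in $z$. So in either case, for
infinitely many $n$, there is a set $W_n$ of reduced words of length $n$, with
a common value $z_n$ of $\rho$, such that $\log\#W_n\ge cz_n$. In case (ii) we
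can also arrange that, for some $x_n\in\R$,
\begin{equation}\label{e:cluster}
 |t_a-x_n|=O(|\lambda_a|)\qquad\text{for all }a\in W_n.
\end{equation}

Let $\theta_n$ be the law of a uniform element of $W_n$ followed by a fixed
infinite word, and let $\sigma$ be the shift. Along a subsequence,
$n^{-1}\sum_{k<n}\sigma^k\theta_n$ converges to a reduced invariant measure
$\mu$, and $z_n/n\to\chi(\mu)$.

Fix $\ell$. Suppose that a function $Z$ on $\I^\ell$ and a number $A\ge0$
satisfy
\begin{equation}\label{e:A}
 H_{\theta_n}\bigl(Z(\omega_{k+1}^{k+\ell})\bigm|\omega_1^k\bigr)\le A
 \qquad\text{for all $n$ and $0\le k\le n-\ell$.}
\end{equation}
Then
\[
 H_{\theta_n}\bigl(\omega_{k+1}^{k+\ell}\bigm|Z(\omega_{k+1}^{k+\ell})\bigr)
 \ge H_{\theta_n}(\omega_1^{k+\ell})-H_{\theta_n}(\omega_1^k)-A.
\]
The sum of the right side over $k$ is at least
$\ell\log\#W_n-O(\ell^2)-nA$. Conditional entropy is concave and continuous on
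the probability measures on $\I^\ell$, so
\begin{equation}\label{e:var}
 H_\mu\bigl(\omega_1^\ell\bigm|Z(\omega_1^\ell)\bigr)\ge c\chi(\mu)\ell-A.
\end{equation}

For (i), take $Z$ constant and $A=0$. This gives $\hks(\mu)\ge c\chi(\mu)$.
Both sides are integrals over the ergodic decomposition, so some reduced
component satisfies the same inequality.

For (ii), take $Z=Z_\ell$. Suppose $a\in W_n$ begins with $a'a''$, where
$|a'|=k$ and $|a''|=\ell$. By \eqref{e:cluster},
$|t_{a'a''}-x_n|=O(|\lambda_{a'a''}|)$, and therefore
\[
 |t_{a''}-f_{a'}^{-1}(x_n)|=O(|\lambda_{a''}|).
\]
Thus $a'$ and $\lambda_{a''}$ determine $Z_\ell(a'')$ up to $O(1)$ choices.
Hence \eqref{e:A} holds with $A=O(\log(\ell+1))$, and \eqref{e:var} is the
desired bound.
\end{proof}

\subsection{The local count}

\begin{proof}[Proof of Theorem~\ref{t:D}(ii)]
The lower bound holds because $M(z)\ge1$ and $\#S(z)=O(2^zM(z))$.

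For the upper bound, let $0<c<\limsup z^{-1}\log M(z)$ and take $\mu$ from
Lemma~\ref{l:var}(ii). Write $\mu=\int\mu'\,dP(\mu')$ for its ergodic
decomposition. By \eqref{e:equiv} and Theorem~\ref{t:C}, almost every
component satisfies
\[
 \ell^{-1}H_{\mu'}(Z_\ell)\longrightarrow\min\{\chi(\mu'),\hks(\mu')\}.
\]
By concavity,
\[
 H_\mu(\omega_1^\ell\mid Z_\ell)=H_\mu(\omega_1^\ell)-H_\mu(Z_\ell)
 \le H_\mu(\omega_1^\ell)-\int H_{\mu'}(Z_\ell)\,dP(\mu').
\]
Divide by $\ell$ and let $\ell\to\infty$. Bounded convergence and \eqref{e:hs}
yield
\[
 c\chi(\mu)\le\int\bigl(\hks(\mu')-\chi(\mu')\bigr)^+\,dP(\mu')
 \le(s-1)^+\chi(\mu).
\]
Hence $c\le(s-1)^+$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:BC}]
The IFS $\{\lambda x-1,\lambda x+1\}$ is admissible and has no exact overlaps.
So $s=1/\chi>1$, where $\chi=-\log\lambda$. By Theorem~\ref{t:D}(ii),
\[
 \sup_x\nu_\lambda(B(x,\lambda^n))=O\bigl(2^{-n}M(\chi n)\bigr)
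 \le2^{-n+(s-1)\chi n+o(n)}=\lambda^{n-o(n)}.\qedhere
\]
\end{proof}

\subsection{A product formula}
To handle exact overlaps for arbitrary ratios, we use the arithmetic of the
field $\Bbbk\subset\R$ generated by the $\lambda_i$ and $t_i$. Product formulas
for finitely generated fields are well known; see for instance \cite{Mor}. We
include a construction since we also need property (ii) below.

\begin{lemma}\label{l:prod}
There are a measure space $(V,dv)$ and absolute values $|\cdot|_v$ on $\Bbbk$,
$v\in V$, which are non-archimedean outside a set $V_\infty$ of finite measure,
such that:
\begin{enumerate}
\item for each $x\in\Bbbk\setminus\{0\}$, the function $v\mapsto\log|x|_v$ is
integrable and has integral $0$;
\item the set $\{v:|\lambda_i|_v<1\text{ for all }i\in\I\}$ has positive
measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a transcendence basis $\xi=(\xi_1,\ldots,\xi_d)$ of $\Bbbk$, possibly
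empty. After adding integers, we may assume that all $\xi_j\ge1$. Equip
$\mathbb T=\{z\in\mathbb C^d:|z_j|=\xi_j\text{ for all }j\}$ with its uniform
probability measure. For non-zero $P\in\Z[x_1,\ldots,x_d]$, the number
$\mathfrak m(P)=\int_{\mathbb T}\log|P|$ is finite and non-negative, by
Jensen's formula applied in one variable at a time. In particular, almost
every $z\in\mathbb T$ has algebraically independent coordinates.

On $\Bbbk_0=\Q(\xi)$, take the following absolute values.
\begin{itemize}
\item For each such $z$, take $P(\xi)\mapsto|P(z)|$, with the measure on
$\mathbb T$.
\item For each prime $p$, take the Gauss norm, which assigns to $P$ the
largest $p$-adic absolute value of a coefficient, with weight $1$.
\item For each non-constant irreducible $Q\in\Z[x_1,\ldots,x_d]$, up to sign,
take $2^{-\operatorname{ord}_Q}$, with weight $\mathfrak m(Q)$.
\end{itemize}
Property (i) is immediate for $x=p$ and $x=Q(\xi)$, and so it holds on
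$\Bbbk_0$ by unique factorization.

Write $\Bbbk=\Bbbk_0(\vartheta)$. Replace each absolute value $v_0$ above by
its extensions $v$ to $\Bbbk$, with the weight multiplied by the local degree
$n_v$. Over $z\in\mathbb T$, this amounts to taking all embeddings
$\Bbbk\to\mathbb C$ with $\xi\mapsto z$. These are indexed by the roots of the
minimal polynomial of $\vartheta$ specialized at $z$, which can be enumerated
measurably.

For $x\ne0$, we have
$\log^+|x|_v\le\mathbf 1_{V_\infty}(v)+\max_c\log^+|c|_{v_0}$, where $c$ runs
over the coefficients of the monic minimal polynomial of $x$ over $\Bbbk_0$.
The same bound for $1/x$ shows that $\log|x|_v$ is integrable. Its integral
vanishes because of the identity
$\sum_{v\mid v_0}n_v\log|x|_v=\log|N_{\Bbbk/\Bbbk_0}(x)|_{v_0}$.

Finally, $\vartheta$ is a simple root of its minimal polynomial. For $z$ near
$\xi$, the specialized polynomial therefore has a root near $\vartheta$. The
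corresponding embedding moves each $\lambda_i$ only slightly. Since
$\xi\in\mathbb T$, this proves (ii).
\end{proof}

\subsection{Free subsystems}
Distinct maps may of course generate exact overlaps. We now show that, for
typical words, appending one short common suffix destroys all of them.

\begin{proposition}\label{p:free}
Let $\mu$ be a reduced ergodic measure and let $0<c<\hks(\mu)/\chi(\mu)$. Then
there is a finite set of at least $|r|^{-c}$ compositions of the $f_i$, with a
common ratio $r$ satisfying $|r|<1$, which freely generates a semigroup.
\end{proposition}
\begin{proof}
Let $q_i=\PP(\omega_1=i)$. With $V$ as in Lemma~\ref{l:prod}, define the
integrable functions
\[
 \varphi(v)=\sum_iq_i\log|\lambda_i|_v,\qquad
 A(v)=\mathbf 1_{V_\infty}(v)
 +\sum_i\Bigl(\bigl|\log|\lambda_i|_v\bigr|+\log^+|t_i|_v\Bigr).
\]
By that lemma, the positive and negative parts $\varphi^+,\varphi^-$ have the
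same integral $\kappa$, and $\kappa>0$. Choose $\delta>0$ with
$c(1+\delta)\chi(\mu)<\hks(\mu)$. Then let $\eps>0$ be small and $n$ be large.

By the Shannon--McMillan--Breiman theorem, the ergodic theorem and the
pigeonhole principle, there is a set $W$ of at least $2^{(\hks(\mu)-\eps)n}$
reduced words of length $n$ with two properties. All the words have the same
letter counts, and in every prefix of length $k\le n$ the number of
occurrences of each letter $i$ is within $\eps n$ of $kq_i$.

Let $b$ be a word in which each $i$ occurs $\lfloor\delta nq_i\rfloor$ times.
The maps $f_{ab}$, $a\in W$, are distinct. They have a common ratio $r$, with
\[
 -\log|r|=(1+\delta)\chi(\mu)n+O(\eps n).
\]
Thus $\#W\ge|r|^{-c}$ if $\eps$ is small. Likewise, for every $v\in V$,
\begin{equation}\label{e:r}
 \log|r|_v\le(1+\delta)n\varphi(v)+2\eps nA(v).
\end{equation}
The differences of their translation parts form the set
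$D=\{t_a-t_{a'}:a,a'\in W\}$. Each $y\in D$ is a sum of $2n$ terms
$\pm\lambda_{a''}t_i$, where $a''$ is a prefix of a word in $W$. Hence
\begin{equation}\label{e:U}
 |y|_v\le U_v,\qquad\text{where}\quad
 \log U_v=n\varphi^+(v)+2\eps nA(v).
\end{equation}
Here the factor $2n$ from the triangle inequality on $V_\infty$ has been
absorbed by taking $\eps n\ge\log(2n)$.

Suppose that two different words in the maps $f_{ab}$ have the same
composition. Comparing ratios shows that they have equal length. Cancelling
their common prefix, we obtain a relation
\[
 y_0+y_1r+\cdots+y_Nr^N=0,\qquad y_k\in D,\quad y_0\ne0.
\]
It follows that, for every $v$,
\[
 |y_0|_v\le2^{\mathbf 1_{V_\infty}(v)}\,U_v\min\{1,|r|_v\}.
\]
Indeed, this comes from the relation when $v\notin V_\infty$ and $|r|_v<1$, or
when $v\in V_\infty$ and $|r|_v\le1/2$. Otherwise it is implied by
\eqref{e:U}. Take logarithms and integrate. By the product formula,
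\eqref{e:r} and \eqref{e:U},
\[
 0\le n\kappa-(1+\delta)n\kappa+5\eps n\int A
 =n\Bigl(5\eps\int A-\delta\kappa\Bigr).
\]
For small $\eps$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}(i)]
The sets $f(K)$, $f\in S(z)$, cover $K$, so $h\le\min\{1,s\}$. Conversely, let
$0<c<s$. Apply Lemma~\ref{l:var}(i) with a constant in $(c,s)$, and then
Proposition~\ref{p:free}. The resulting IFS has a common ratio, so it is
admissible. Since it is free, its uniform Bernoulli measure satisfies
$\hmap/\chi\ge c$. Its attractor lies in $K$, and Theorem~\ref{t:C} gives
$h\ge\min\{1,c\}$.
\end{proof}

\section{Dimensions of inhomogeneous attractors}\label{s:inhom}

\subsection{Proof of the dimension formulas}
We now carry out the covering argument of \cite[\S4]{OR}, counting maps
instead of words. We use the standard description
$\Lambda=K\cup\bigcup_af_a(F)$, where $a$ runs over all finite words. We also
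use that multiplying either radius by a bounded factor changes covering
numbers in $\R$ by a bounded factor.

\begin{proposition}\label{p:cover}
For every IFS and every non-empty compact $F\subset\R$, uniformly in
$0\le v\le u$,
\[
 -o(u)\le\beta_\Lambda(u,v)-\Phi_h(\beta_F)(u,v)
 \le\sup_{0\le z\le v}\log M(z)+o(u).
\]
If $h=1$, the term involving $M$ can be omitted.
\end{proposition}
\begin{proof}
We start with the lower bound. If $z\le v$ and $f\in S(z)$, then
$f(F)\subset\Lambda$ gives $\beta_\Lambda(u,v)\ge\beta_F(u-z,v-z)-O(1)$.

Suppose next that $v\le z\le u$, and put $w=z-v$. The sets $f(\Lambda)$,
$f\in S(w)$, cover $K$ and have diameter $O(2^{-w})$. The lower box dimension
of $K$ is at least $h$, so we can select at least $2^{hw-o(u)}$ of these sets
which are pairwise $2^{-w}$-separated. Fix $f'\in S(v)$. For the selected maps
$f$, the sets $f'f(F)\subset\Lambda$ lie in a common interval of length
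$O(2^{-v})$ and are $2^{-z-\rmax}$-separated. Therefore
\[
 \beta_\Lambda(u,v)\ge h(z-v)+\beta_F(u-z,0)-o(u).
\]

We turn to the upper bound. If $h=1$, taking $z=u$ gives
$\Phi_h(\beta_F)(u,v)\ge u-v\ge\beta_\Lambda(u,v)-O(1)$. So assume that $h<1$.
Then $s=h$ by Theorem~\ref{t:D}(i).

Let $\mathcal Z$ consist of $u$ and the multiples of $\rmax$ in $[0,u]$. Every
$f_a$ with $\rho(a)\le u$ belongs to $S(z)$ for some $z\in\mathcal Z$. The set
$K$ and the sets $f_a(F)$ with $\rho(a)>u$ are contained in
$\bigcup_{f\in S(u)}f(\Lambda)$. Thus $\Lambda$ lies within distance
$O(2^{-u})$ of
\[
 \bigcup_{z\in\mathcal Z}\Lambda_z,\qquad\text{where}\quad
 \Lambda_z=\bigcup_{f\in S(z)}f(F).
\]
As $\#\mathcal Z=O(u+1)$, it suffices to bound $N_{2^{-u}}(\Lambda_z\cap J)$
for each $z\in\mathcal Z$ and each interval $J$ of length $O(2^{-v})$.

If $z\le v$ and $f(F)$ meets $J$, then $f(0)$ is within $O(2^{-z})$ of $J$.
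There are $O(M(z))$ such maps in $S(z)$, and so
\[
 N_{2^{-u}}(\Lambda_z\cap J)=O\bigl(M(z)\,2^{\beta_F(u-z,v-z)}\bigr).
\]
If $z>v$, each $f\in S(z)$ can be written as $f'\circ f_a$ with $f'\in S(v)$
and $\rho(a)\le z-v+\rmax$. If $f(F)$ meets $J$, then so does $f'(\Lambda)$,
which leaves $O(M(v))$ choices of $f'$. By \eqref{e:growth}, there are at most
$2^{h(z-v)+o(u)}$ choices of $f_a$. Hence
\[
 N_{2^{-u}}(\Lambda_z\cap J)\le M(v)\,2^{h(z-v)+\beta_F(u-z,0)+o(u)}.
\]
These two estimates correspond to the two terms in the definition of $\Phi_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The formula for $g_\Lambda$ is the case $v=0$ of Proposition~\ref{p:cover}.
Since $g_F(w)\le w\,\dimuB F+o(u)$ uniformly for $w\le u$, it gives
$\dimuB\Lambda\le\max\{h,\dimuB F\}$. The reverse inequality holds because
$K\cup F\subset\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
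If $h<1$, then Theorem~\ref{t:D} gives $s<1$ and $\log M(z)=o(z)$. So
\eqref{e:main} follows from Proposition~\ref{p:cover} for every value of $h$.

The passage to the Assouad spectrum is as in \cite[Theorem~E]{OR}; here is a
direct argument. Let $v=\theta u$. For $z\le v$ we have
$v-z\le\theta(u-z)$ and $u-z\ge(1-\theta)u$. Hence the first term in
$\Phi_h(\beta_F)(u,v)$ is at most $(u-v)\dimuAs\theta F+o(u)$. The second is
at most $(u-v)\max\{h,\dimuB F\}+o(u)$, and $\dimuB F\le\dimuAs\theta F$.

Conversely, $z=u$ gives $\dimAs\theta\Lambda\ge h$. Moreover, every pair
$(u',v')$ with $0\le v'\le\theta u'$ has the form $(u-z,\theta u-z)$, with
$u=(u'-v')/(1-\theta)$ and $z=u-u'\in[0,\theta u]$. This gives
$\dimAs\theta\Lambda\ge\dimuAs\theta F$.
\end{proof}

\subsection{Two examples}\label{ss:ex}
We finish by showing that the results do not extend to the plane or to
conformal maps. The first example adapts a mechanism from \cite{BFM}, in which
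too many cylinders are confined to a line.

\begin{example}
Let $K\subset\R^2$ be the attractor of the maps $x\mapsto(x+d)/4$, where
\[
 d\in\{(i+j\sqrt2,0):i,j\in\{0,1,2,3\}\}\cup\{(0,1),(0,2),(0,3)\}.
\]
We claim that $\dimuB K<2=\dimAs{1/2}K$. In particular, \eqref{e:main} fails
when $F$ is a point of $K$.

Fix the second coordinates of $n$ digits, and suppose $k$ of them are zero.
The $16^k$ corresponding cylinders lie in a strip of height $4^{-n}$ and
bounded length. So they can be covered by
$O(\min\{16^k,4^n\})=O(4^k2^n)$ balls of radius $4^{-n}$. Summing over the
second coordinates gives $N_{4^{-n}}(K)=O(2^n(4+3)^n)$. Thus
$\dimuB K\le\log14/\log4<2$.

On the other hand, $K$ contains $4^{-n}(K+(i+j\sqrt2,0))$ for all integers
$0\le i,j<4^n$. There is a constant $c>0$ such that at least $c4^n$ of the
numbers $i+j\sqrt2$ lie in one unit interval, and such that these numbers are
$c4^{-n}$-separated. The separation holds since
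$|p+q\sqrt2|\,|p-q\sqrt2|\ge1$ for integers $(p,q)\ne(0,0)$. Also, $K$ has a
point at every height in $[0,1]$. The corresponding copies of $K$ therefore
lie in a ball of radius $O(4^{-n})$ and contain at least $c16^n$ points which
are $c16^{-n}$-separated. Hence $\beta_K(4n,2n)\ge4n-O(1)$, as claimed.
\end{example}

\begin{example}
The M\"obius maps $f_0(x)=x/2$ and $f_1(x)=x/(2+x)$ are contractions of
$[0,1]$ with attractor $K=\{0\}$. They satisfy $f_i(1/n)=1/(2n+i)$. For
$F=\{1\}$ we therefore obtain $\Lambda=\{0\}\cup\{1/n:n\ge1\}$. This set has
box dimension $1/2$, although $K$ and $F$ are single points.
\end{example}

\begin{thebibliography}{FHOR15}

\bibitem[BFM19]{BFM}
S.~Baker, J.~M. Fraser and \'A.~M\'ath\'e,
\emph{Inhomogeneous self-similar sets with overlaps},
Ergodic Theory Dynam. Systems \textbf{39} (2019), 1--18.

\bibitem[Fen07]{Feng}
D.-J. Feng,
\emph{Gibbs properties of self-conformal measures and the multifractal
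formalism}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 787--812.

\bibitem[FH09]{FH}
D.-J. Feng and H.~Hu,
\emph{Dimension theory of iterated function systems},
Comm. Pure Appl. Math. \textbf{62} (2009), 1435--1500.

\bibitem[Fra12]{Fra12}
J.~M. Fraser,
\emph{Inhomogeneous self-similar sets and box dimensions},
Studia Math. \textbf{213} (2012), 133--156.

\bibitem[Fra20]{FraBook}
J.~M. Fraser,
\emph{Assouad dimension and fractal geometry},
Cambridge University Press, 2020.

\bibitem[Fra24]{FraSurvey}
J.~M. Fraser,
\emph{Inhomogeneous attractors and box dimension}, arXiv:2407.08404.

\bibitem[Fra26]{FraFlat}
J.~M. Fraser,
\emph{Quantitative flatness and obstructions in Fourier analysis},
arXiv:2606.13170.

\bibitem[FHOR15]{FHOR}
J.~M. Fraser, A.~M. Henderson, E.~J. Olson and J.~C. Robinson,
\emph{On the Assouad dimension of self-similar sets with overlaps},
Adv. Math. \textbf{273} (2015), 188--214.

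\bibitem[FY16]{FY}
J.~M. Fraser and H.~Yu,
\emph{Assouad type spectra for some fractal families}, arXiv:1611.08857.

\bibitem[Hoc14]{Hoc}
M.~Hochman,
\emph{On self-similar sets with overlaps and inverse theorems for entropy},
Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem[JR21]{JR}
T.~Jordan and A.~Rapaport,
\emph{Dimension of ergodic measures projected onto self-similar sets with
overlaps}, Proc. Lond. Math. Soc. \textbf{122} (2021), 191--206.

\bibitem[KK26]{KK}
S.~Kittle and C.~Kogler,
\emph{The exact overlaps conjecture for self-similar measures on the real
line}, arXiv:2610.10511.

\bibitem[LW77]{LW}
F.~Ledrappier and P.~Walters,
\emph{A relativised variational principle for continuous transformations},
J. Lond. Math. Soc. \textbf{16} (1977), 568--576.

\bibitem[Mor00]{Mor}
A.~Moriwaki,
\emph{Arithmetic height functions over finitely generated fields},
Invent. Math. \textbf{140} (2000), 101--142.

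\bibitem[Ope26]{OAI}
OpenAI,
\emph{The entropy-rate dimension formula for self-similar measures on the
line}, preprint, 2026, result 148 at \texttt{github.com/openai/math}.

\bibitem[OR25]{OR}
V.~Orgov\'anyi and A.~Rutar,
\emph{Two-scale branching functions and inhomogeneous attractors},
arXiv preprint, October 2025.

\bibitem[Rap20]{Rap}
A.~Rapaport,
\emph{Proof of the exact overlaps conjecture for systems with algebraic
contractions}, arXiv:2001.01332.

\bibitem[Shm19]{Shm}
P.~Shmerkin,
\emph{On Furstenberg's intersection conjecture, self-similar measures, and the
$L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem[Var19a]{VarA}
P.~P. Varj\'u,
\emph{Absolute continuity of Bernoulli convolutions for algebraic parameters},
J. Amer. Math. Soc. \textbf{32} (2019), 351--397.

\bibitem[Var19b]{VarT}
P.~P. Varj\'u,
\emph{On the dimension of Bernoulli convolutions for all transcendental
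parameters}, Ann. of Math. \textbf{189} (2019), 1001--1011.

\end{thebibliography}
\end{document}
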